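\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{The Husimi densities of the quantized cat map:\\ correlations, scars and supremum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonnenmacher and Voros compared the phase space densities of the eigenfunctions of a quantized cat map with those of a random state. For a random state the mean square of the density tends to $2$, and its supremum is logarithmic. We decide both predictions for Hecke eigenfunctions, when the inverse Planck constant is a prime $p$. The first holds for every nondegenerate Hecke eigenfunction. In fact, the whole two-point function agrees with the random one, up to a power saving. The second fails: $p^{1-o(1)}$ of the eigenfunctions have a peak at the origin which exceeds every power of $\log p$. We also bound the supremum by a power of $p$ smaller than $p^{1/2}$. The main tool is an estimate for short sums of a trace function along a binary quadratic form.
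\end{abstract}

\section{Introduction}

A \textit{quantum state} on the torus $\TT^2=\R^2/\Z^2$, at Planck constant $1/p$, is a unit vector in the space $\HH$ of complex functions on $\F_p$, with the product $\langle\varphi,\phi\rangle=\sum_x\varphi(x)\overline{\phi(x)}$. In this paper $p$ is a large prime. Write $e(x)=e^{2\pi ix}$. To every point $z=(z_1,z_2)$ one attaches the Gaussian wave packet
\[
g_z(x)=(2p)^{1/4}\sum_{m\equiv x\ (p)}e^{-\pi(m-pz_2)^2/p}\,e(mz_1).
\]
The \textit{Husimi density} of a state $\varphi$ is
\[
H_\varphi(z)=|\langle\varphi,g_z\rangle|^2 .
\]
It is a probability density on $\TT^2$, and it describes $\varphi$ down to the Planck scale $p^{-1/2}$.

A basic problem of quantum chaos is to describe $H_\varphi$ when $\varphi$ is an eigenfunction of a quantized chaotic map. Quantum ergodicity concerns the weak convergence of $H_\varphi$ to $1$, and does not see the fluctuations of the density. Nonnenmacher and Voros \cite{NV} proposed to measure these by the norms of $H_\varphi$, notably $\|H_\varphi\|_2$ and $\|H_\varphi\|_\infty$, and to compare the result with a random state.

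\subsection{Model example (random states)}

Let $\varphi$ be uniformly distributed on the unit sphere of $\HH$. As $p\to\infty$, the amplitudes $\langle\varphi,g_z\rangle$ become complex Gaussian variables. This leads to two predictions. The first is
\begin{equation}\label{pred}
\int_{\TT^2}H_\varphi(z)H_\varphi(z+y)\,dz\approx1+e^{-\pi p\|y\|^2},
\end{equation}
where $\|y\|$ is the distance from $y$ to $\Z^2$. In particular $\|H_\varphi\|_2^2\to2$. The second is that $\|H_\varphi\|_\infty$ has order $\log p$.

Numerical data for cat maps agree well with this model, except that some eigenfunctions have an unusually high peak, or \textit{scar}, at the origin \cite{NV,N2}. The problem is to decide whether the agreement, and the exception, persist in the limit.

\subsection{Hecke eigenfunctions}

Fix $A\in SL_2(\Z)$ with $|\Tr A|>2$. The quantized cat map is the operator $\rho(A)$, where $\rho$ is the Weil representation of $SL_2(\F_p)$. For $A\equiv I\pmod 2$ this is, up to conventions, the model of Hannay and Berry \cite{HB}. Our proofs do not need the congruence.

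The centralizer $T$ of $A$ in $SL_2(\F_p)$ is a torus, which may be split or non-split. Following Kurlberg and Rudnick \cite{KR1}, the joint eigenvectors of $\rho(T)$ are called \textit{Hecke eigenfunctions}. Let $\sigma_T$ be the quadratic character of $T$. Every character $\chi\ne\sigma_T$ occurs in $\HH$ exactly once. We let $\varphi_\chi$ be a corresponding unit vector and put $H_\chi=H_{\varphi_\chi}$.

\begin{theorem}\label{main}
Let $\eps>0$. For all large primes $p$, the densities $H_\chi$, $\chi\neq\sigma_T$, have the following properties.
\begin{enumerate}
\item \emph{Correlations.} For every $\chi$ and every $y\in\TT^2$,
\[
\int_{\TT^2}H_\chi(z)H_\chi(z+y)\,dz=1+e^{-\pi p\|y\|^2}+O\big(p^{-1/144+\eps}\big).
\]
In particular $\|H_\chi\|_2^2=2+O(p^{-1/144+\eps})$.
\item \emph{Scars.} There is $c=c(A)>0$ such that at least $p^{1-\eps}$ characters $\chi$ satisfy
\[
H_\chi(0)\ge\exp\Big(c\,\frac{\sqrt{\log p}}{\log\log p}\Big).
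\]
\item \emph{Supremum.} For every $\chi$,
\[
\|H_\chi\|_\infty\ll p^{1/2-1/144+\eps}.
\]
\end{enumerate}
\end{theorem}

Thus the first prediction holds for each individual eigenfunction, and the second is false. The character $\sigma_T$ occurs only when $T$ is split. Its eigenspace is then two-dimensional, and it contains the crystalline states of \cite{N1}, whose densities are periodic with respect to a lattice.

\subsection{Earlier work and method}

The Fourier coefficients of $H_\chi$ are the matrix coefficients of $\varphi_\chi$, multiplied by a Gaussian of width $\sqrt p$. The non-trivial matrix coefficients are $O(p^{-1/2})$. This is due to Degli Esposti, Graffi and Isola in the split case \cite{DGI}, and to Gurevich and Hadani in general \cite{GH}; see also \cite{GHS}. Summing absolute values gives
\[
\|H_\chi\|_2\ll1,\qquad\|H_\chi\|_\infty\ll p^{1/2}.
\]
To go further one needs cancellation between different coefficients. They are indexed by a disc of radius about $\sqrt p$ in the plane $\F_p^2$, and at this radius completing the sum gives no saving.

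For split $T$, the function $\varphi_\chi$ is explicit in terms of multiplicative characters \cite{KR2}, and Property 3 is related to the Burgess bounds for mixed character sums \cite{HP}. The sum which appears in Property 1 for $y=0$ is close to the algebraic twists of modular forms studied in \cite{FKM}. Here we treat both kinds of tori together, with an arbitrary linear phase.

The matrix coefficient at $n\in\Z^2$ depends only on the value $Q(n)$ of a quadratic form. We cut the disc into short progressions $v+ba$, following the shift method of Vinogradov and Burgess, as developed in \cite{FI,FM,KMS}. Along a progression, $Q$ is a quadratic polynomial in $b$. We obtain nearly $p^2$ different polynomials, while square root cancellation over the space of all quadratic polynomials costs only $p^{3/2}$. The difference is the source of the saving. To prove this cancellation we use Xu's passage from moments to stratification \cite{X}, in the form given to it by Fouvry, Kowalski, Michel and Sawin \cite{FKMS}.

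The scars have a different origin. Elements of small height in the real quadratic field of $A$ reduce to elements of $T$ which move $g_0$ to a vector having a sizeable overlap with $g_0$. We show that the phases of these overlaps can be aligned. We then apply Soundararajan's resonance method \cite{S}. That method was used for Hecke--Maass forms in \cite{M}, and for values of theta series in \cite{BT}.

\subsection{Applications}

\subsubsection{Fluctuations at the Planck scale}
Let $u$ be a probability density supported in the unit disc, and let $0<R\le\sqrt p/4$. Consider the local average
\[
H_{\chi,R}(z)=\int H_\chi(z+Rx/\sqrt p)\,u(x)\,dx .
\]
Integrating Property 1 gives
\[
\|H_{\chi,R}-1\|_2^2=\iint e^{-\pi R^2|x-x'|^2}u(x)u(x')\,dx\,dx'+O\big(p^{-1/144+\eps}\big).
\]
Hence, for fixed $u$ and along any sequence of the $\varphi_\chi$, the local averages converge to $1$ in mean square if and only if $R\to\infty$.

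\subsubsection{Matrix coefficients at low frequencies}
Fix $\delta>0$, and let $p^{3/8+\delta}\le X\le p^{1/2}$. Along any sequence of the $\varphi_\chi$, the normalized coefficients $\sqrt p\,\langle\pi(n)\varphi_\chi,\varphi_\chi\rangle$ with $0<|n|\le X$ become distributed according to the semicircle law on $[-2,2]$. Here $\pi$ is the Heisenberg representation. This follows from Weyl's criterion and Theorem \ref{short} below, applied with $m>3/(8\delta)$.

\subsection{Structure of the paper}

Section \ref{rep} expresses $H_\chi$ through an exponential sum $K$. Section \ref{geo} describes the sheaf behind $K$ and proves the estimate for short sums. Section \ref{hus} proves Theorem \ref{main}. Three technical statements are proved in the Appendix.

\subsection{Remark about the scope}

The random model also predicts that the values of $H_\chi$ are exponentially distributed. We do not prove this; Property 1 gives the second moment of that law. We also do not determine the true order of $\max_\chi\|H_\chi\|_\infty$, and we do not treat composite moduli. The exponent $1/144$ has not been optimized.

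Implied constants may depend on $A$, on $\eps$, and on the integers $r,m$ introduced below. They are uniform in $p$ and $\chi$.

\section{Preliminaries from representation theory}\label{rep}

\subsection{The Heisenberg and Weil representations}

Let $\psi(x)=e(x/p)$, let $\sigma$ be the Legendre character of $\F_p^\times$, and let $\omega(v,v')=v_1v_2'-v_2v_1'$. Fractions inside $\psi$ are taken in $\F_p$. For $v\in\F_p^2$ put
\[
\pi(v)\varphi(x)=\psi\big(v_2x+\tfrac12v_1v_2\big)\,\varphi(x+v_1).
\]
Then $\pi(v)\pi(v')=\psi(\frac12\omega(v,v'))\pi(v+v')$. The Weil representation is the unitary representation of $SL_2(\F_p)$ on $\HH$ which satisfies $\rho(g)\pi(v)\rho(g)^{-1}=\pi(gv)$. We use the following formula \cite[Section II]{GHS}. If $g-I$ is invertible and $\kappa=(g+I)(g-I)^{-1}$, then
\begin{equation}\label{kernel}
\Tr\big(\rho(g)\pi(v)\big)=\sigma\big(-\det(\kappa+I)\big)\,\psi\big(\tfrac14\omega(\kappa v,v)\big).
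\end{equation}

\subsection{The Fourier series of a Husimi density}

For $n\in\Z^2$ put $c_n=(-1)^{n_1n_2}e^{-\pi|n|^2/2p}$. For every $\varphi\in\HH$ we have
\begin{equation}\label{fourier}
H_\varphi(z)=\sum_{n\in\Z^2}c_n\,\langle\pi(n)\varphi,\varphi\rangle\,e(-n\cdot z).
\end{equation}
Indeed, expanding the square gives
\[
H_\varphi(z)=\sqrt{2p}\sum_{m,n_1\in\Z}\varphi(m+n_1)\overline{\varphi(m)}\;e^{-\pi n_1^2/2p}\,e^{-2\pi(m+n_1/2-pz_2)^2/p}\,e(-n_1z_1).
\]
Now apply Poisson summation to $m$ in each residue class modulo $p$, and use $e(n_1n_2/2p)=(-1)^{n_1n_2}\psi(\frac12n_1n_2)$.

The sign in $c_n$ is a combination of linear phases:
\begin{equation}\label{sign}
(-1)^{n_1n_2}=\tfrac12\big(1+(-1)^{n_1}+(-1)^{n_2}-(-1)^{n_1+n_2}\big).
\end{equation}
Put $X_0=\sqrt p\,\log p$. In \eqref{fourier}, and in the similar series below, the terms with $|n|>X_0$ contribute $O(p^{-10})$. We will discard them.

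\subsection{The Hecke torus}

Define
\[
J=A-A^{-1},\qquad D=(\Tr A)^2-4,\qquad Q(v)=\omega(Jv,v).
\]
The matrix $J$ has trace zero, and $J^2=DI$. The integer $D$ is positive and is not a square. The integral form $Q$ has discriminant $\Delta=4D$. We assume $p\nmid\Delta$ and put $\nu=\sigma(D)$.

The form $Q$ is proportional to the norm on a lattice in $\mathbb Q(\sqrt D)$, so it does not vanish on $\Z^2\setminus\{0\}$. The divisor bound and the unit theorem give, for $X\ge1$ and every integer $l$,
\begin{equation}\label{reps}
\#\{n\in\Z^2:|n|\le X,\ Q(n)=l\}\ll X^\eps .
\end{equation}
Since $Q(n)\ll p\log^2p$ for $|n|\le X_0$, it follows that
\begin{equation}\label{repsp}
\#\{n\in\Z^2:|n|\le X_0,\ Q(n)\equiv l\ (\mathrm{mod}\ p)\}\ll p^\eps .
\end{equation}

The torus $T$ consists of the elements of determinant one in the algebra $\F_p[J]$. It is cyclic of order $p-\nu$. Its elements other than $I$ are
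\[
t_y=(yJ+I)(yJ-I)^{-1},\qquad y\in\F_p,\quad Dy^2\ne1,
\]
and for $g=t_y$ we have $\kappa=yJ$.

Let $\alpha\mapsto\bar\alpha$ be the involution of $\F_p[J]$ with $\bar J=-J$. Then $\sigma_T(\alpha/\bar\alpha)=\sigma(\det\alpha)$. Taking $\alpha=J(yJ+I)$ gives $\sigma_T(t_y)=\nu\,\sigma(Dy^2-1)$. Formula \eqref{kernel} therefore becomes
\begin{equation}\label{torus}
\Tr\big(\rho(t_y)\pi(v)\big)=\nu\,\sigma_T(t_y)\,\psi\big(\tfrac14yQ(v)\big).
\end{equation}

\subsection{Matrix coefficients}

Let $P_\chi=|T|^{-1}\sum_{t\in T}\bar\chi(t)\rho(t)$ be the projector on the $\chi$-eigenspace. Suppose that $\chi\ne\sigma_T$, so that the character $\theta=\bar\chi\sigma_T$ is non-trivial. By \eqref{torus} with $v=0$ we have $\Tr P_\chi=1$. For $v\neq0$ we have $\Tr\pi(v)=0$, and hence
\begin{equation}\label{coef}
\langle\pi(v)\varphi_\chi,\varphi_\chi\rangle=\frac{\nu\sqrt p}{p-\nu}\,K(Q(v)),\qquad
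K(x)=\frac1{\sqrt p}\sum_{Dy^2\ne1}\theta(t_y)\,\psi\big(\tfrac14xy\big).
\end{equation}
The function $K$ is real, because $t_{-y}=t_y^{-1}$.

\section{Sheaves and short sums}\label{geo}

We fix an identification of $\overline{\mathbb Q}_\ell$ with $\mathbb C$, for a prime $\ell\ne p$. Weights refer to this identification.

\subsection{The sheaf of matrix coefficients}

\begin{proposition}\label{sheaf}
The restriction of $K$ to $\F_p^\times$ is the trace function of a lisse sheaf $\KK$ of rank two on $\mathbb G_m$, pure of weight zero, with the following properties.
\begin{enumerate}
\item The local monodromy at $0$ is unipotent and non-trivial.
\item The local monodromy at $\infty$ is the sum of two tame twists of the Artin--Schreier characters $\mathcal L_{\psi(\lambda x)}$ and $\mathcal L_{\psi(-\lambda x)}$, where $\lambda=1/(4\sqrt D)\in\overline{\F}_p$.
\item The geometric and arithmetic monodromy groups are both $SL_2$.
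\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{Asheaf}.

For $r\ge1$, let $K_r$ be the trace function of $\Sym^r\KK$, extended by $K_r(0)=0$. It is defined on every finite extension of $\F_p$. It is real, and $|K_r|\le r+1$. On $\F_p^\times$ we have
\[
K_1=K,\qquad K_2=K^2-1 .
\]

\subsection{Complete sums}

Let $k$ be a finite extension of $\F_p$, and let $\mathcal P(k)$ be the three-dimensional space of polynomials of degree at most two over $k$. For $m\ge1$ and $\mathbf b=(b_1,\dots,b_{6m})\in k^{6m}$ put
\[
\Sigma_k(\mathbf b)=\sum_{f\in\mathcal P(k)}\ \prod_{i=1}^{6m}K_r(f(b_i)).
\]
These sums have square root cancellation on average over a small box.

\begin{proposition}\label{complete}
If $B$ is an integer with $p^{1/(2m)}\le B\le p$, then
\[
\sum_{\mathbf b\in\{1,\dots,B\}^{6m}}|\Sigma_{\F_p}(\mathbf b)|\ll B^{6m}p^{3/2}.
\]
\end{proposition}

The proof is in Appendix \ref{Acomplete}.

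\subsection{Short sums}

\begin{theorem}\label{short}
Let $r,m\ge1$ and $1\le X\le p^{1/2+1/(4m)}$. Then, uniformly in $z\in\R^2$,
\[
\sum_{n\in\Z^2,\ |n|\le X}K_r(Q(n))\,e(n\cdot z)\ll p^\eps X^2\Big(\frac{p^{3/2+3/(2m)}}{X^4}\Big)^{1/(6m)}.
\]
\end{theorem}

\begin{IEEEproof}
Denote the sum by $S$, and put $B=\lceil p^{1/(2m)}\rceil$. If $X<B$, the trivial bound suffices. So assume $X\ge B$.

\emph{Directions.} If $a\in\Z^2$ and $0<|a|\le X/B$, then $0<|Q(a)|<p/2$. Choose one such vector for each value that $Q$ takes on them, and call the resulting set $\mathcal D$. The values $Q(a)$, $a\in\mathcal D$, are non-zero and distinct modulo $p$. By \eqref{reps},
\begin{equation}\label{dirs}
|\mathcal D|\gg p^{-\eps}X^2/B^2 .
\end{equation}
For $a\in\mathcal D$ and $v\in\Z^2$ with $|v|\le2X$, define $f_{v,a}\in\mathcal P(\F_p)$ by
\[
f_{v,a}(b)=Q(v+ba).
\]

The map $(v,a)\mapsto f_{v,a}$ is at most two-to-one. Indeed, the leading coefficient $Q(a)$ determines $a$. The middle coefficient confines $v$ modulo $p$ to a line whose direction is $Q$-orthogonal to $a$. This direction is not isotropic, because $Q$ is non-degenerate and $Q(a)\ne0$. The constant coefficient $Q(v)$ therefore leaves at most two points of the line. Finally, $v$ is determined by its residue, since $4X<p$.

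\emph{Shifting.} For $f\in\mathcal P(\F_p)$ put
\[
F_f(\beta)=\sum_{b=1}^BK_r(f(b))\,e(b\beta),\qquad M(f)=\sup_{\beta\in\R}|F_f(\beta)|.
\]
The part of $F_f$ in which $b$ runs over a subinterval is a convolution of $F_f$ with a Dirichlet kernel, so it is $O(M(f)\log p)$. Substitute $n=v+ba$ in $S$, and average over $a\in\mathcal D$ and $1\le b\le B$. This gives
\[
S=\frac1{|\mathcal D|B}\sum_{a\in\mathcal D}\ \sum_{|v|\le2X}e(v\cdot z)\sum_{\substack{1\le b\le B\\|v+ba|\le X}}K_r(f_{v,a}(b))\,e(b\,a\cdot z).
\]
The disc is convex, so the inner sum runs over an interval. By H\"older's inequality and the two-to-one property,
\begin{equation}\label{holder}
|S|\ll\frac{\log p}{|\mathcal D|B}\,\big(|\mathcal D|X^2\big)^{1-1/(6m)}\Big(\sum_{f\in\mathcal P(\F_p)}M(f)^{6m}\Big)^{1/(6m)}.
\end{equation}

\emph{Estimation.} The trigonometric polynomial $F_f^{3m}$ has at most $3mB$ frequencies. By Cauchy--Schwarz,
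\[
M(f)^{6m}\le3mB\int_0^1|F_f(\beta)|^{6m}\,d\beta .
\]
Expand the power, sum over $f$ and use Proposition \ref{complete}. We obtain
\[
\sum_fM(f)^{6m}\ll B\sum_{\mathbf b\in\{1,\dots,B\}^{6m}}|\Sigma_{\F_p}(\mathbf b)|\ll B^{6m+1}p^{3/2}.
\]
Together with \eqref{dirs} and \eqref{holder}, this yields $|S|\ll p^\eps X^2(B^3p^{3/2}/X^4)^{1/(6m)}$, as required.
\end{IEEEproof}

We will take $m=6$, for which the bound is $X^{17/9}p^{7/144+\eps}$. A radial Gaussian is an average of indicator functions of discs. Consequently, for $\tau\in\{1,2\}$ and uniformly in $z$,
\begin{equation}\label{gauss}
\sum_{n\in\Z^2}e^{-\pi|n|^2/\tau p}\,K_r(Q(n))\,e(n\cdot z)\ll p^{1-1/144+\eps}.
\end{equation}

\section{The Husimi densities}\label{hus}

\subsection{Proof of Property 1}

By \eqref{fourier} and Parseval's identity,
\[
\int_{\TT^2}H_\chi(z)H_\chi(z+y)\,dz=\sum_{n\in\Z^2}e^{-\pi|n|^2/p}\,|\langle\pi(n)\varphi_\chi,\varphi_\chi\rangle|^2\,e(n\cdot y).
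\]
The term $n=0$ equals $1$. If $0<|n|\le X_0$ and $p\nmid Q(n)$, then \eqref{coef} gives
\[
|\langle\pi(n)\varphi_\chi,\varphi_\chi\rangle|^2=\frac{1+K_2(Q(n))}{p}+O(p^{-2}).
\]
By \eqref{repsp} there are only $O(p^\eps)$ other non-zero vectors with $|n|\le X_0$, and each contributes $O(1/p)$. The integral is therefore
\[
1+\frac1p\sum_ne^{-\pi|n|^2/p}e(n\cdot y)+\frac1p\sum_ne^{-\pi|n|^2/p}K_2(Q(n))\,e(n\cdot y)+O(p^{-1+\eps}).
\]
By Poisson summation, the second term equals
\[
\sum_{n\in\Z^2}e^{-\pi p|y+n|^2}=e^{-\pi p\|y\|^2}+O(e^{-\pi p/4}).
\]
By \eqref{gauss}, the third term is $O(p^{-1/144+\eps})$. This proves Property 1.

\subsection{Proof of Property 2}

For $t\in T$ put $W(t)=\langle\rho(t)g_0,g_0\rangle$. For every character $\chi$ of $T$ put $h_\chi=\|P_\chi g_0\|^2$. Then $W=\sum_\chi h_\chi\chi$, and $h_\chi=H_\chi(0)$ for $\chi\ne\sigma_T$.

By \eqref{fourier}, the operator $\varphi\mapsto\langle\varphi,g_0\rangle g_0$ is $\sum_nc_n\pi(n)$. Multiplying by $\rho(t)$ and taking the trace, we get
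\begin{equation}\label{W}
W(I)=p+o(1),\qquad W(t_y)=\nu\,\sigma_T(t_y)\sum_{n\in\Z^2}c_n\,\psi\big(\tfrac14yQ(n)\big).
\end{equation}
Apply Parseval's identity on $T$ and then on $\F_p$, and use \eqref{repsp}. This gives
\begin{equation}\label{second}
\sum_\chi h_\chi^2=\frac1{|T|}\sum_{t\in T}|W(t)|^2\ll p+\sum_{l\in\F_p}\Big|\sum_{Q(n)\equiv l}c_n\Big|^2\ll p^{1+\eps}.
\end{equation}

\subsubsection{Elements of small height}
For $\alpha=u+w\sqrt D\in\Z[\sqrt D]$ put $\bar\alpha=u-w\sqrt D$ and $\hgt(\alpha)=\max(|\alpha|,|\bar\alpha|)$. The height is submultiplicative. If $p\nmid\alpha\bar\alpha$, define
\[
t(\alpha)=(uI+wJ)(uI-wJ)^{-1}\in T .
\]
This map is multiplicative, and $t(\bar\alpha)=t(\alpha)^{-1}$.

\begin{lemma}[Overlap lemma]\label{overlap}
Let $\alpha=u+w\sqrt D\in1+\Delta^2\Z[\sqrt D]$. Assume that $w\ne0$, $\gcd(u,w)=1$ and $\hgt(\alpha)\le p^{1/10}$. Then $t=t(\alpha)$ is different from $I$, and
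\[
\mathrm{Re}\,\big(\sigma_T(t)W(t)\big)\ge c_1\,p/\hgt(\alpha),
\]
where $c_1>0$ depends only on $A$.
\end{lemma}

The proof is in Appendix \ref{Aoverlap}. We may assume $c_1\le\frac12$.

Put $k=\lfloor\log p/(10\log\log p)\rfloor$. We claim that there are elements
\[
\varpi_1,\dots,\varpi_k\in1+\Delta^2\Z[\sqrt D]
\]
whose norms are, up to sign, distinct primes, and whose heights are at most $L=C\sqrt{k\log k}$, where $C=C(A)$.

To see this, choose a non-zero ideal $\mathfrak m$ of the ring of integers of $\mathbb Q(\sqrt D)$ which is contained in $\Delta^2\Z[\sqrt D]$. By the prime ideal theorem for ray classes, there are $\gg Y/\log Y$ prime ideals of degree one and norm at most $Y$ which have a generator in $1+\mathfrak m$. At most two of them have a given norm. The units in $1+\mathfrak m$ have finite index in the unit group, so the generator can be chosen of height $O(\sqrt Y)$. Taking $Y$ to be a large multiple of $k\log k$ proves the claim.

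For large $p$ we have $L\le\log p$, and so $L^k\le p^{1/10}$.

\subsubsection{Resonance}
For $E\subset\{1,\dots,k\}$ put $t_E=\prod_{i\in E}t(\varpi_i)$. If $E\ne E'$, then $t_Et_{E'}^{-1}=t(\alpha)$, where
\[
\alpha=\prod_{i\in E\setminus E'}\varpi_i\ \prod_{i\in E'\setminus E}\bar\varpi_i .
\]
The norm of $\alpha$ is squarefree and different from $\pm1$. Hence $\gcd(u,w)=1$ and $w\ne0$. Moreover $\hgt(\alpha)\le L^{|E\triangle E'|}$. So Lemma \ref{overlap} applies, and in particular the elements $t_E$ are distinct.

Define
\[
\mathcal R(\chi)=\sum_E\sigma_T(t_E)\chi(t_E).
\]
Then $|\mathcal R(\chi)|\le2^k$ and $\sum_\chi|\mathcal R(\chi)|^2=2^k|T|$. On the other hand,
\[
\sum_\chi|\mathcal R(\chi)|^2h_\chi=\sum_{E,E'}(\sigma_TW)(t_Et_{E'}^{-1})\ge c_1p\sum_{E,E'}L^{-|E\triangle E'|}=c_1p\,2^k\Big(1+\frac1L\Big)^k .
\]
Put $\Lambda=\frac14c_1(1+1/L)^k$, and let $\mathcal X$ be the set of characters with $h_\chi\ge\Lambda$. The lower bound above is $4p2^k\Lambda$. Since $|T|\le2p$, the characters outside $\mathcal X$ contribute at most half of it. By Cauchy--Schwarz and \eqref{second},
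\[
2p\,2^k\Lambda\le\sum_{\chi\in\mathcal X}|\mathcal R(\chi)|^2h_\chi\ll4^k\,|\mathcal X|^{1/2}p^{1/2+\eps}.
\]
Now $2^k=p^{o(1)}$, and
\[
\log\Lambda\gg\frac kL\gg\frac{\sqrt{\log p}}{\log\log p}.
\]
Thus $|\mathcal X|\ge p^{1-o(1)}$. Removing $\sigma_T$ from $\mathcal X$, we obtain Property 2.

\subsection{Proof of Property 3}

By \eqref{fourier}, \eqref{repsp} and \eqref{coef},
\[
H_\chi(z)=\frac{\nu\sqrt p}{p-\nu}\sum_{n\in\Z^2}c_n\,K_1(Q(n))\,e(-n\cdot z)+O(1).
\]
By \eqref{sign}, the sum is a combination of four sums of the form \eqref{gauss}. Hence $H_\chi(z)\ll p^{1/2-1/144+\eps}$. This completes the proof of Theorem \ref{main}.

\appendices

\section{Proof of Proposition \ref{sheaf}}\label{Asheaf}

The Lang isogeny of the algebraic torus underlying $T$ attaches to $\theta$ a lisse sheaf of rank one and weight zero. Let $\mathcal L$ be its pullback under $y\mapsto t_y$, extended by zero to the affine line. Over $\overline\F_p$, it is a non-trivial Kummer sheaf in the variable $(y\sqrt D+1)/(y\sqrt D-1)$. So $\mathcal L$ has non-trivial tame monodromy at the two points $\pm1/\sqrt D$, and is unramified at all other points, including $\infty$.

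Let $\KK$ be the Fourier transform of $\mathcal L$ with kernel $\psi(\frac14xy)$, normalized by a constant twist so that its trace function is $K$. We use the following facts about the Fourier transform of a geometrically irreducible, non-constant, everywhere tame, pure middle extension sheaf \cite{L}, \cite[Sections 7.3--7.5]{K}.
\begin{itemize}
\item The transform is again a geometrically irreducible pure middle extension, and it is lisse on $\mathbb G_m$.
\item At $\infty$, it is a direct sum indexed by the finite singular points $y_0$. The summand is the Artin--Schreier character given by the kernel at $y=y_0$, tensored with a tame representation. Its dimension is the drop in rank at $y_0$.
\item At $0$, the quotient by the inertia invariants is tame. Its dimension is the rank of the original sheaf. It is unipotent if the original sheaf is unipotent at $\infty$.
\end{itemize}
Thus $\KK$ has rank two and weight zero, and 2) holds. At $0$, the invariants form a line and inertia acts trivially on the quotient. This gives 1).

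The determinant of $\KK$ is unramified on the affine line and tame at $\infty$. It is therefore geometrically trivial. So the geometric monodromy group is an irreducible algebraic subgroup of $SL_2$ which contains a non-trivial unipotent element. Such a group contains two distinct one-parameter unipotent subgroups, and hence equals $SL_2$.

It follows also that the Frobenius elements at the points of $\F_p^\times$ have a common determinant $\delta$, with $|\delta|=1$. By purity, their traces lie in $\sqrt\delta\,\R$. The traces are real. They are not all zero, because $\sum_xK(x)^2\ge p-2$ by Parseval's identity, while $K(0)=-p^{-1/2}$. Hence $\delta=1$, which proves 3).

\section{Proof of Proposition \ref{complete}}\label{Acomplete}

We first estimate sums in one variable, then the moments of $\Sigma_k$. We then deduce the proposition by the argument of \cite{X,FKMS}.

\subsection{Sums in one variable}

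Call a tuple $(f_1,\dots,f_{2m})\in\mathcal P(k)^{2m}$ \textit{paired} if every non-constant $f_j$ is equal to $\pm f_{j'}$ for some $j'\ne j$. There are $|k|$ choices for each constant entry. The non-constant entries fall into classes of size at least two, with $O(|k|^3)$ choices for each class. So the number of paired tuples is $O(|k|^{3m})$.

\begin{lemma}\label{onevar}
If the tuple is not paired, then
\[
\sum_{b\in k}\ \prod_{j=1}^{2m}K_r(f_j(b))\ll|k|^{1/2}.
\]
\end{lemma}

\begin{IEEEproof}
Constant polynomials contribute bounded factors, and we omit them. Assume that $f_1$ is non-constant and that $f_1\ne\pm f_j$ for $j\ne1$. Let $U\subset\mathbb A^1$ be the complement of the zeros of the $f_j$. Let $G\subset\prod_jSL_2$ be the geometric monodromy group of $\bigoplus_jf_j^*\KK$ on $U$. Since $SL_2$ is connected, $G$ surjects onto every factor.

We show that $G$ contains the first factor, by the usual Goursat argument \cite[Section 1.8]{K}. The intersection of $G$ with this factor is normal in $SL_2$. If it is a proper subgroup, it is finite. In that case the Lie algebra of $G$ embeds in the sum of the Lie algebras of the other factors, and it surjects onto that of the first. Each of these copies of $\mathfrak{sl}_2$ is an irreducible $G$-module. Hence, for some $j\neq1$, there is a geometric isomorphism
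\[
f_1^*\Sym^2\KK\simeq f_j^*\Sym^2\KK .
\]

By Proposition \ref{sheaf}, the finite singular points of $f^*\Sym^2\KK$ are exactly the zeros of $f$. So $f_1$ and $f_j$ have the same zeros in $\overline\F_p$. At $\infty$, the wild constituents of $f^*\Sym^2\KK$ are tame twists of $\mathcal L_{\psi(\pm2\lambda f)}$. As the degrees are smaller than $p$, one of $f_1\pm f_j$ must be constant. It vanishes at a common zero, so $f_1=\pm f_j$. This is a contradiction.

Since $G$ contains the first factor and $r\ge1$, the sheaf $\bigotimes_jf_j^*\Sym^r\KK$ has no geometric coinvariants. Its cohomology with compact support is thus concentrated in degree one. The sheaf has bounded rank, it is tame at the finite points, and its breaks at $\infty$ are at most two. By the Euler--Poincar\'e formula, $\dim H^1_c=O(1)$. The lemma follows from the trace formula and Deligne's theorem \cite{D}.
\end{IEEEproof}

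\subsection{Moments}

Expanding the power and changing the order of summation, we get
\[
\sum_{\mathbf b\in k^{6m}}\Sigma_k(\mathbf b)^{2m}=\sum_{f_1,\dots,f_{2m}}\Big(\sum_{b\in k}\prod_{j=1}^{2m}K_r(f_j(b))\Big)^{6m}.
\]
The paired tuples contribute $O(|k|^{3m}\cdot|k|^{6m})$. By Lemma \ref{onevar}, the others contribute $O(|k|^{6m}\cdot|k|^{3m})$. So, for every finite extension $k$ of $\F_p$,
\begin{equation}\label{moment}
\sum_{\mathbf b\in k^{6m}}|\Sigma_k(\mathbf b)|^{2m}\ll|k|^{9m}.
\end{equation}

\subsection{Stratification}

Extend $\Sym^r\KK$ by zero to $\mathbb A^1$, and pull it back under each of the maps $(f,\mathbf b)\mapsto f(b_i)$. Take the tensor product, and let $\mathcal M$ be its direct image with compact support on $\mathbb A^{6m}$. The trace function of $\mathcal M$ over $k$ is $\Sigma_k$. By \cite{D}, the complex $\mathcal M$ is mixed.

The rank, the number of singular points and the Swan conductors of $\Sym^r\KK$ are bounded, and so are the degrees of the maps. Quantitative sheaf theory \cite[Section 6]{QST} therefore gives the following statement, with constants depending only on $r$ and $m$. There is a partition of $\mathbb A^{6m}_{\F_p}$ into $O(1)$ smooth connected locally closed subvarieties, whose closures have degree $O(1)$. On each of them the cohomology sheaves of $\mathcal M$ are lisse, of total rank $O(1)$.

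Let $Z$ be a stratum which has an $\F_p$-point, and let $s=\dim Z$. Then $Z$ is geometrically connected. In the Grothendieck group of lisse sheaves on $Z$, write
\[
[\mathcal M|_Z]=\sum_ja_j[\mathcal W_j],
\]
with distinct irreducible sheaves $\mathcal W_j$ and non-zero integers $a_j$. If the sum is empty, then $\Sigma_{\F_p}$ vanishes on $Z$. Otherwise, each $\mathcal W_j$ is pure \cite{D}, and we let $w$ be the largest weight. Then
\begin{equation}\label{onZ}
|\Sigma_{\F_p}(\mathbf b)|\ll p^{w/2}\qquad\text{for }\mathbf b\in Z(\F_p).
\end{equation}

We claim that
\begin{equation}\label{sw}
s+mw\le9m .
\end{equation}
Fix $p$ and let $k=\F_{p^d}$, with $d\to\infty$. Suppose that $\mathcal W_i$ and $\mathcal W_j$ have weight $w$, and denote their trace functions by $\tau_i$ and $\tau_j$. By the trace formula and Deligne's theorem,
\[
|k|^{-s-w}\sum_{\mathbf b\in Z(k)}\tau_i(\mathbf b)\overline{\tau_j(\mathbf b)}=\Tr\big(\mathrm{Fr}^d\mid V_{ij}\big)+o(1),
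\]
where $V_{ij}$ is the space of geometric coinvariants of $\mathcal W_i\otimes\mathcal W_j^\vee$. The eigenvalues of Frobenius on $V_{ij}$ have modulus one. The tensor product is semisimple, so by Schur's lemma the eigenvalue $1$ occurs once if $i=j$, and does not occur otherwise. The constituents of smaller weight are negligible in this normalization. Hence the Ces\`aro mean over $d$ of
\[
|k|^{-s-w}\sum_{\mathbf b\in Z(k)}|\Sigma_k(\mathbf b)|^2
\]
tends to the sum of the $a_j^2$ over the constituents of weight $w$, which is at least $1$. Since $|Z(k)|\ll|k|^s$, H\"older's inequality gives
\[
\sum_{\mathbf b\in Z(k)}|\Sigma_k(\mathbf b)|^{2m}\gg|k|^{s+mw}
\]
for infinitely many $d$. Comparing with \eqref{moment}, we obtain \eqref{sw}.

A variety of dimension $s$ and bounded degree has $O(B^s)$ points in a grid with $B$ values in each coordinate. This follows from B\'ezout's theorem, by induction on $s$. By \eqref{onZ}, the stratum $Z$ contributes $O(B^sp^{w/2})$ to the sum in the proposition. If $w\le3$, this is $O(B^{6m}p^{3/2})$. If $w>3$, then \eqref{sw} and $B^m\ge p^{1/2}$ give
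\[
B^sp^{w/2}\le B^{6m}p^{3/2}\big(p^{1/2}/B^m\big)^{w-3}\le B^{6m}p^{3/2}.
\]
Summing over the strata proves the proposition.

\section{Proof of Lemma \ref{overlap}}\label{Aoverlap}

We have $|u|,|w|\le\hgt(\alpha)\le p^{1/10}$ and $0<|\alpha\bar\alpha|<p$. Multiplying the numerator and the denominator of $t(\alpha)$ by $J$ shows that $t=t_y$, where $y=u/(wD)$ in $\F_p$. In particular $t\ne I$.

Put $N=4wD$. Then $4\Delta^2\mid N$, $\gcd(u,N)=1$ and $|N|\ll p^{1/10}$. Let $\bar p$ be an inverse of $p$ modulo $N$. By the Chinese remainder theorem,
\[
\psi\big(\tfrac14yQ(n)\big)=e\Big(\frac{uQ(n)}{Np}\Big)\,e\Big(-\frac{u\bar p\,Q(n)}{N}\Big).
\]
Write $Q(x)=x^{\mathsf T}Sx$ with $S$ symmetric, and let $\eta$ be the real number $u/(wD)$. Formula \eqref{W} becomes
\begin{equation}\label{theta}
\sigma_T(t)W(t)=\nu\sum_{n\in\Z^2}\gamma(n)\Phi(n),
\end{equation}
where
\[
\gamma(n)=(-1)^{n_1n_2}\,e\Big(-\frac{u\bar p\,Q(n)}N\Big),\qquad
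\Phi(x)=\exp\Big(-\frac\pi{2p}\,x^{\mathsf T}(I-i\eta S)x\Big).
\]
The function $\gamma$ is periodic modulo $N$. Let $\gamma_0$ be its mean value.

\subsection{The arithmetic factor}

We show that
\begin{equation}\label{mean}
\gamma_0=\nu\sqrt\Delta/|N| .
\end{equation}
The integral matrix $2S$ has determinant $-\Delta$. Consider the quadratic form $Q/N$ and the lattice $\Gamma=N(2S)^{-1}\Z^2$. Since $\Delta^2\mid N$, the form takes integer values on $\Gamma$. The dual lattice is $\Z^2$, and $[\Z^2:\Gamma]=N^2/\Delta$. Milgram's formula \cite[Appendix 4]{MH} states that
\[
\sum_{n\in\Z^2/\Gamma}e\big(Q(n)/N\big)=[\Z^2:\Gamma]^{1/2}\,e(\mathrm{sign}/8).
\]
The form is indefinite, so its signature is zero. The mean of $e(Q(n)/N)$ is therefore $\sqrt\Delta/|N|$.

For $\mu\in\Z^2$, the vector $h=\frac N2(2S)^{-1}\mu$ is integral. Since $4\Delta^2\mid N$,
\[
\frac{Q(n+h)}N\equiv\frac{Q(n)}N+\frac{\mu\cdot n}2\pmod 1 .
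\]
So multiplication by $(-1)^{\mu\cdot n}$ does not change the mean. By \eqref{sign}, neither does multiplication by $(-1)^{n_1n_2}$.

Finally, apply the automorphism of $\mathbb Q(e(1/N))$ which raises $e(1/N)$ to the power $-u\bar p$. It multiplies $\sqrt\Delta$ by the value at $-u\bar p$ of the Kronecker character $(\frac\Delta\cdot)$. This character is even and has period $\Delta$. We have $u\equiv1\pmod\Delta$ and $(\frac\Delta p)=\nu$. This proves \eqref{mean}.

\subsection{The archimedean factor}

Let $s_1>0>s_2$ be the eigenvalues of $S$. The Gaussian integral gives
\[
\widehat\Phi(0)=2p\,(1-i\eta s_1)^{-1/2}(1-i\eta s_2)^{-1/2},
\]
with principal branches, and
\[
|\widehat\Phi(\xi)|\le2p\,\exp\big(-2\pi p\ \xi^{\mathsf T}(I+\eta^2S^2)^{-1}\xi\big).
\]
Expand $\gamma$ in characters modulo $N$, and apply Poisson summation in \eqref{theta}. The frequencies $\xi$ lie in $N^{-1}\Z^2$, and their coefficients have modulus at most one. Since $|N|$ and $|\eta|$ are $O(p^{1/10})$, the non-zero frequencies contribute $O(p^{-10})$. By \eqref{mean},
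\[
\sigma_T(t)W(t)=\frac{2p\sqrt\Delta}{|N|}\,(1-i\eta s_1)^{-1/2}(1-i\eta s_2)^{-1/2}+O(p^{-10}).
\]
The last two factors have arguments of opposite signs, each smaller than $\pi/4$ in absolute value. The real part of their product is therefore at least $1/\sqrt2$ times its modulus, and the modulus is $\gg(1+|\eta|)^{-1}$. Hence
\[
\mathrm{Re}\,\big(\sigma_T(t)W(t)\big)\gg\frac p{|N|(1+|\eta|)}\gg\frac p{|u|+|w|}\gg\frac p{\hgt(\alpha)} .
\]
This proves the lemma.

\end{document}
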